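\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Per}{\mathrm{PerCSP}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\M}{\mathcal M}

\title{A Dichotomy for Periodic Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the finite constraint languages according to the difficulty of satisfying rules that must hold at every point of $\Z^d$. We show that, for $d\ge 2$, this problem is decidable if the language has a weak near-unanimity polymorphism and $\Pi^0_1$-complete otherwise. The borderline is thus the same as in the dichotomy theorem for finite constraint satisfaction problems, but it needs no complexity-theoretic assumption. The main step is that, for such languages, every satisfiable set of rules has a periodic model. For $d=1$, we bound the period by a polynomial, which gives a dichotomy between P and \textsc{PSpace}-complete. We also transfer both results to metric rules over dense time.
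\end{abstract}

\section{Introduction}

This paper determines which kinds of constraints remain manageable when they are required to hold at all moments of time, or at all points of a grid. We first illustrate the problem by a small planning task.

\subsection{Planning an endless rota}

Suppose that each pump of a plant is, in any given hour, running, on standby or being serviced. The operator has rules such as
\begin{description}
\item[(Cover)] whenever pump $x$ is serviced, pump $y$ is running, and eight hours later at least one of the two is on standby.
\end{description}
Such rules mention distances between moments but no particular moment. The operator wants to know whether they can be obeyed forever and, if so, would like a rota that repeats after a reasonably short time. In general, this is too much to ask: $r$ Boolean variables can be forced to act as a binary counter, which repeats only after $2^r$ steps. If the rules range over a two-dimensional grid, there may be solutions none of which is periodic, and the existence of a solution is undecidable (Berger, 1966). It is therefore natural to restrict the relations that the rules may use.

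\subsection{Periodic constraint satisfaction}

For finitely many constraints over a finite domain, the effect of such restrictions is fully understood. The constraint satisfaction problem $\CSP(\Gamma)$ of a language $\Gamma$ is in P if $\Gamma$ is preserved by a weak near-unanimity (WNU) operation, and NP-complete otherwise (Bulatov, 2017; Zhuk, 2020).

Much less is known about infinite, periodically specified instances. Orlin (1981) proved that Boolean satisfiability is \textsc{PSpace}-complete in dimension one. Marathe, Hunt, Rosenkrantz, and Stearns (1998) studied Boolean languages under several kinds of periodic specification. Freedman (1998) showed that periodic 2-SAT on $\Z^2$ is decidable whereas periodic 3-SAT is not. He proposed this contrast as an infinite counterpart of the one between P and NP. Chen (2005) took up the problem over arbitrary finite domains and identified two tractable subclasses. In symbolic dynamics, Kitchens and Schmidt (1989) established the density of periodic points in group shifts, and Salo and T\"orm\"a (2012) investigated shifts with other algebraic structure.

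These results leave two questions, which, as far as we know, have remained open. \emph{Which languages have a decidable periodic problem? Is the pattern observed by Freedman valid for all finite-domain CSPs?} A polynomial-time algorithm for finite instances is of no direct help here. It can test larger and larger parts of the grid, but does not tell us when to stop.

\subsection{Horn rules and canonical models}

Our approach has a parallel in temporal logic. Metric temporal logic with punctual operators (`exactly $r$ time units later') is undecidable over dense time (Alur \& Henzinger, 1993). Brandt, Kalayc{\i}, Ryzhikov, Xiao, and Zakharyaschev (2018) showed that its Horn fragment \textsl{datalogMTL} is nevertheless decidable. Their chase procedure builds a canonical model, and it treats all moments of time alike. As a result, the model is as regular as the input: it is constant on the sections into which the timeline is cut by the greatest common divisor of the input numbers.

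In that work, as in ours, a closure property of the set of models allows one to narrow this set, uniformly in time, to a single model that inherits the regularity of the rules. For Horn rules, the property is closure under intersection, and the narrowing involves no choices. For other languages, choices are unavoidable. For instance, the rule `$x$ changes its Boolean value at every step' has two models, and neither is invariant under translation. We show that closure under a WNU operation is enough to make all the necessary choices in boundedly many rounds, each of which preserves a translation group of finite index.

\subsection{Our contribution}

We answer both questions. Let $\Gamma$ be a finite language over a finite domain. The following table summarises our classification of its periodic problem:
\begin{center}
\begin{tabular}{|l|c|c|}\hline
 & $\Gamma$ has a WNU polymorphism & $\Gamma$ has none\\\hline
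$d=1$ & in P; a model of polynomial period & \textsc{PSpace}-complete\\\hline
$d\ge 2$ & decidable; a periodic model & $\Pi^0_1$-complete\\\hline
\end{tabular}
\end{center}
The right column follows from known reductions (Section~\ref{sec:spec}), and the new results are in the left one. In Section~\ref{sec:models}, we prove that every nonempty subshift over $\Z^d$ closed under an idempotent WNU operation contains a periodic point. In Section~\ref{sec:one}, we bound the period for $d=1$. In Section~\ref{sec:dense}, we use sections in the style of Brandt et al.\ to obtain the same borderline for metric rules over the real line.

The case distinction in our narrowing step is due to Zhuk (2020, 2021). Comparing subsets of the domain by their probabilities recalls the work of Barto and Kozik (2016) on robust satisfiability, and the treatment of linear equations by commutative algebra follows the tradition of Kitchens and Schmidt (1989). Symmetric solutions were also used by Klin, Kopczy\'nski, Ochremiak, and Toru\'nczyk (2015) to decide infinite CSPs built from atoms. There, a fully invariant solution always exists, whatever the language.

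\section{Periodic Specifications}\label{sec:spec}

A \emph{language}, $\Gamma$, is a finite set of relations on a finite set $A$. We always assume that $\Gamma$ contains equality. A \emph{$d$-dimensional specification}, $\Pi$, over $\Gamma$ consists of a finite set $V$ of variables and a finite set of \emph{rules}
$$R(x_1@u_1,\dots,x_k@u_k),\qquad R\in\Gamma,\quad x_i\in V,\quad u_i\in\Z^d .$$
The \emph{offsets} $u_i$ are written in unary. The elements of $\Omega=V\times\Z^d$ are called \emph{sites}. A \emph{model} of $\Pi$ is a map $\sigma\colon\Omega\to A$ such that
$$\bigl(\sigma(x_1,t+u_1),\dots,\sigma(x_k,t+u_k)\bigr)\in R$$
for every rule and \emph{every} $t\in\Z^d$. The group $\Z^d$ acts on sites, and on maps defined on sites, by translation. Such a map has \emph{period} $N\ge 1$ if it is fixed by $N\Z^d$, and is \emph{periodic} if it has some period. We denote by $\Per_d(\Gamma)$ the problem of deciding whether a given $d$-dimensional specification over $\Gamma$ has a model.

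A \emph{polymorphism} of $\Gamma$ is an operation on $A$ that, applied coordinatewise, preserves every relation of $\Gamma$. It then also preserves the set of models of any specification. An operation $f$ of arity at least 3 is a \emph{WNU operation} if
$$f(b,a,\dots,a)=f(a,b,a,\dots,a)=\dots=f(a,\dots,a,b)\quad\text{for all }a,b\in A .$$
It is \emph{idempotent} if $f(a,\dots,a)=a$ for all $a$.

\begin{example}\label{ex:basic}\em
Let $A=\{0,1\}$ and $d=1$.

(\emph{a}) Horn clauses are preserved by ternary conjunction. A satisfiable Horn specification has a least model. Being unique, this model has period 1.

(\emph{b}) The relation $\ne$ is preserved by the majority operation. The models of the rule $x@0\ne x@2^j$ have least period $2^{j+1}$.

(\emph{c}) Linear equations modulo 2 are preserved by $a+b+c$. Consider the rules $x_1@1-x_1@0=1$ and $x_{i+1}@1-x_{i+1}@0=x_i@0$, for $1\le i<r$. They say that the $r$th difference of $x_r$ is 1, and so the least period of a model is the least power of 2 exceeding $r$.
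\end{example}

We need the following known results. Here, a \emph{pp-formula} is an existentially quantified conjunction of atoms, and 3SAT is the structure on $\{0,1\}$ whose relations are defined by clauses with three literals.

\begin{fact}\label{f:csp}
$(i)$ If $\Gamma$ has a WNU polymorphism, then $\CSP(\Gamma)$ is in \textup{P} \textup{(Bulatov, 2017; Zhuk, 2020)}.

$(ii)$ Otherwise, for some $m\ge1$, there is a structure on $A^m$ that is homomorphically equivalent to \textup{3SAT} and whose relations, viewed as relations on $A$, are definable by pp-formulas over $\Gamma$ \textup{(Bulatov, Jeavons, \& Krokhin, 2005; Mar\'oti \& McKenzie, 2008; Barto, Opr\v sal, \& Pinsker, 2018)}.
\end{fact}

\begin{proposition}\label{p:hard}
Suppose $\Gamma$ has no WNU polymorphism. Then $\Per_1(\Gamma)$ is \textsc{PSpace}-hard. For $d\ge 2$, $\Per_d(\Gamma)$ is $\Pi^0_1$-hard, and some satisfiable $d$-dimensional specification over $\Gamma$ has no periodic model.
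\end{proposition}
\begin{proof}
Given a specification over 3SAT, we replace each variable by $m$ variables and each rule by the atoms of the pp-formula from Fact~\ref{f:csp}~$(ii)$. For the quantified variables of this formula, we take variables that are fresh for the rule, with offset 0. By applying the two homomorphisms at every site, we see that the new specification has a model iff the old one does, and that a periodic model of the new one gives a periodic model of the old one. So it suffices to consider 3SAT. Longer clauses and Boolean circuits can be expressed in it with auxiliary variables.

For $d=2$, take a set of Wang tiles and a variable for each tile. The rules say that some tile is present at each point and that adjacent tiles match. A (periodic) model gives a (periodic) tiling, and a tiling gives a model. Both claims now follow from the results of Berger (1966). For $d>2$, we pad the offsets with zeros.

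For $d=1$, we recall the standard argument; cf.\ Orlin (1981). Let the variables encode a configuration of a deterministic polynomial-space machine and a binary clock long enough for the machine to halt. At each step, the clock is incremented and the machine makes a move, halting configurations being repeated. When the clock overflows, the configuration must be accepting and is replaced by the initial one. A model exists iff the machine accepts.
\end{proof}

From now on, suppose $\Gamma$ has a WNU polymorphism. We may assume that it has an idempotent one, $f$. Indeed, $\Gamma$ can be replaced by its core, as homomorphisms in both directions map models to models and preserve periods. The core has a WNU polymorphism $f'$. The map $\alpha(a)=f'(a,\dots,a)$ is an automorphism of the core, and so we can take $f=\alpha^{-1}\circ f'$.

A \emph{subuniverse} is a nonempty subset of $A$ closed under $f$, which we also regard as an algebra. A \emph{term operation} is a composition of $f$ and projections. As $f$ is idempotent, the fibres of a surjective homomorphism defined on a subuniverse are subuniverses, too.

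\begin{fact}[Zhuk, 2020, 2021]\label{f:cases}
Every subuniverse $B$ with $|B|\ge 2$ satisfies one of the following conditions.
\begin{description}
\item[(abs)] There are a ternary term operation $\tau$ and a subuniverse $C\subsetneq B$ that \emph{absorbs $B$ with respect to $\tau$}, in the sense that $\tau(C,C,B)\cup\tau(C,B,C)\cup\tau(B,C,C)\subseteq C$.
\item[(free)] There is a homomorphism $h$ from $B$ onto an algebra $S$, $|S|\ge 2$, with the following property. If a subalgebra of $S^k$ projects onto every coordinate, and none of its projections to two distinct coordinates is the graph of a bijection, then it is the whole of $S^k$.
\item[(lin)] There is a homomorphism $h$ from $B$ onto an algebra $S$, $|S|\ge2$, such that $S$ carries the structure of a vector space over a prime field $\F_p$ and $a-b+c$ is a term operation of $S$.
\end{description}
\end{fact}

In Zhuk's terminology, $B$ has a proper binary absorbing subuniverse, a proper centre, an affine quotient or a polynomially complete quotient. The first two cases give (abs), since centres absorb with respect to a ternary term, and the third gives (lin). If the first two cases fail for $B$, they also fail for its quotients, and (free) is then Zhuk's description of the subdirect powers of a polynomially complete quotient. See also the account by Barto, Brady, Bulatov, Kozik, and Zhuk (2024).

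\section{Constructing Periodic Models}\label{sec:models}

We equip $A^\Omega$ with the product topology, in which it is compact. Let $X\subseteq A^\Omega$ be a nonempty closed set that is invariant under translations and preserved by $f$. The set of models of a satisfiable specification is an example.

A \emph{bound} is a map $\rho$ assigning a subuniverse to every site. We set
$$X_\rho=\{\sigma\in X\mid \sigma(\omega)\in\rho(\omega)\text{ for all }\omega\in\Omega\}$$
and call $\rho$ \emph{consistent} if $X_\rho\ne\emptyset$. Bounds play the role of the stages of a chase. We start from the bound with the constant value $A$ and shrink it until all of its values are singletons, keeping it periodic and consistent.

To describe one round, fix a consistent bound $\rho$ of period $N$ and let $G=N\Z^d$. The set $X_\rho$ is closed, $G$-invariant and preserved by $f$. We first discard its transient part. By an \emph{invariant measure} we mean a $G$-invariant Borel probability measure on $X_\rho$.

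\begin{lemma}\label{l:measure}
There is an invariant measure $\mu$ whose support $Z$ contains the support of every invariant measure. The set $Z$ is nonempty, closed, $G$-invariant and preserved by $f$.
\end{lemma}
\begin{proof}
An invariant measure is obtained by averaging the translates of a point mass over growing cubes in $G$ and taking a weak limit point. There are countably many cylinder sets. For each of them that has positive measure under some invariant measure, we pick one such measure. Let $\mu$ be a convex combination of the chosen measures with positive weights. Its support $Z$ contains all the other supports, and is nonempty, closed and $G$-invariant.

If $f$ has arity $k$, the image of the product measure $\mu^k$ under $f$ is again an invariant measure. Its support contains $f(Z,\dots,Z)$ because $f$ is continuous. Hence $f(Z,\dots,Z)\subseteq Z$.
\end{proof}

For a site $\omega$, let $Z_\omega=\{z(\omega)\mid z\in Z\}$, which is a subuniverse contained in $\rho(\omega)$. Fix a subuniverse $B$ with $|B|\ge2$ and let
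$$W=\{\omega\in\Omega\mid Z_\omega=B\}.$$
This set is a union of finitely many $G$-orbits. A \emph{$q$-narrowing} is a family $(C_\omega)_{\omega\in W}$ of subuniverses $C_\omega\subsetneq B$ that has period $qN$ and for which some $z\in Z$ satisfies $z(\omega)\in C_\omega$ for all $\omega\in W$. Our aim is to find a $q$-narrowing for some $q\ge 1$, and we may assume that $W\neq\emptyset$. It is essential that \emph{all} sites of $W$ are narrowed at once. If we dealt with one orbit at a time, each step could split the remaining orbits, and the process might never end.

The cases (abs) and (free) can be treated together. In the former, we fix $\tau$ and let $\mathcal C$ consist of all subuniverses $C\subsetneq B$ that absorb $B$ with respect to this $\tau$. In the latter, $\mathcal C$ consists of the fibres of $h$. An \emph{event at} $\omega\in W$ is a set of the form
$$[\omega,C]=\{z\in Z\mid z(\omega)\in C\},\qquad C\in\mathcal C .$$
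Events are nonempty clopen subsets of $Z$. The same set can be an event at several sites.

\begin{lemma}\label{l:events}
In the cases \textup{(abs)} and \textup{(free)}, the following hold:
\begin{description}
\item[\rm $(i)$] if an event $E$ is disjoint from some event at $\omega$, then $E$ is contained in an event at $\omega$;
\item[\rm $(ii)$] any family of pairwise intersecting events has a common point.
\end{description}
\end{lemma}
\begin{proof}
By compactness, it is enough to prove $(ii)$ for finite families.

Suppose (abs) holds. For $(i)$, let $E=[\omega_0,C]$ and $C'=\{z(\omega)\mid z\in E\}$. This is a subuniverse, and $C'\ne B$ by the disjointness assumption. Take two elements of $C'$ and one of $B$. They are the values at $\omega$ of some $z_1,z_2\in E$ and $z_3\in Z$. As $z_3(\omega_0)\in B$, applying $\tau$ to $z_1,z_2,z_3$ in any order gives a point of $E$. Thus $C'\in\mathcal C$ and $E\subseteq[\omega,C']$.

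For $(ii)$, we use induction on the number $k\ge3$ of events $E_1,\dots,E_k$. For $i=1,2,3$, take $z_i$ lying in all $E_j$ with $j\ne i$. Every $E_j$ contains at least two of the $z_i$, and so it contains $\tau(z_1,z_2,z_3)$.

Suppose (free) holds. The events at a site partition $Z$. Call two sites of $W$ \emph{linked} if they give the same partition. This is an equivalence relation, and $\omega,\omega'$ are linked iff $\{(h(z(\omega)),h(z(\omega')))\mid z\in Z\}$ is the graph of a bijection. By (free), any events at finitely many pairwise unlinked sites have a common point. In particular, disjoint events lie at linked sites, which gives $(i)$. Intersecting events at linked sites are equal, which gives $(ii)$.
\end{proof}

Denote by $\M(\omega)$ the set of those events at $\omega$ whose measure is the largest among the events at $\omega$. The \emph{conflict graph} has the vertex set $\bigcup_{\omega\in W}\M(\omega)$, and two events are adjacent if they are disjoint. The group $G$ acts on this graph because $\mu$ is invariant. For a connected component $K$, let $H_K$ be the subgroup of $G$ that maps $K$ onto itself. We set $c=2^{|A|}$.

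\begin{lemma}\label{l:helly}
In the cases \textup{(abs)} and \textup{(free)}, every component of the conflict graph has at most $c$ elements. Moreover, a $q$-narrowing exists whenever
\begin{equation}\label{eq:q}
qG\cap H_K\subseteq c!\,H_K\quad\text{for all components $K$ with $|K|\ge2$,}
\end{equation}
and some $q\ge1$ satisfies~\eqref{eq:q}.
\end{lemma}
\begin{proof}
Suppose $E\in\M(\omega)$ and $E'\in\M(\omega')$ are disjoint. By Lemma~\ref{l:events}~$(i)$, there are events $F\supseteq E$ at $\omega'$ and $F'\supseteq E'$ at $\omega$. Then
$$\mu(E)\le\mu(F)\le\mu(E')\le\mu(F')\le\mu(E),$$
and so all of these numbers are equal. The clopen set $F'\setminus E'$ has measure 0 and is therefore empty, since $Z$ is the support of $\mu$. Thus $E'=F'\in\M(\omega)$. It follows that \emph{each $\M(\omega)$ is a union of components}. As there are at most $c$ events at a site, every component has at most $c$ elements.

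Suppose $q$ satisfies~\eqref{eq:q}. The group $H_K$ permutes the set $K$, and so $c!\,H_K$ fixes each of its elements. Hence any translation in $qG$ that maps $K$ onto itself fixes each of its elements. We can therefore select one event from every component in a $qG$-invariant way: we select an event in one component of each $qG$-orbit and translate it to the others.

The selected events lie in different components, and so intersect pairwise. By Lemma~\ref{l:events}~$(ii)$, they have a common point $z$. For every $\omega\in W$, the set $\M(\omega)$ contains a whole component, and hence a selected event $[\omega,C_\omega]$. We choose $C_\omega$ for one site in each $qG$-orbit of $W$ and use the same set throughout the orbit. This is a $q$-narrowing, as witnessed by $z$.

It remains to find $q$. There are finitely many $G$-orbits of components and, as $G$ is abelian, finitely many subgroups $H_K$. For each of them, $G$ has a basis $e_1,\dots,e_d$ such that $H_K$ is generated by $m_1e_1,\dots,m_de_d$, for some integers $m_i\ge0$. Any common multiple $q\geq 1$ of all the nonzero numbers $c!\,m_i$ satisfies~\eqref{eq:q}.
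\end{proof}

We turn to the case (lin). Let
$$Y=\{(h(z(\omega)))_{\omega\in W}\mid z\in Z\}\subseteq S^W .$$
This set is nonempty, closed, $G$-invariant and preserved by $a-b+c$. In particular, it is an affine subspace. Let $L$ be the space of those linear functionals $S^W\to\F_p$ that depend on finitely many sites. It is a finitely generated module over the Noetherian ring $\F_p[g_1^{\pm1},\dots,g_d^{\pm1}]$, where $g_1,\dots,g_d$ act as the translations by the standard generators of $G$. Let $M\subseteq L$ be the submodule of functionals that are constant on $Y$, and let $J$ be the ideal generated by $g_1-1,\dots,g_d-1$.

\begin{lemma}\label{l:lin}
In the case \textup{(lin)}, there is $k\ge1$ with $M\cap J^kL\subseteq JM$. For any such $k$, a $q$-narrowing exists whenever $q\ge k$ is a power of $p$.
\end{lemma}
\begin{proof}
The first claim is the Artin--Rees lemma (Eisenbud, 1995, Chapter~5).

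For $\ell\in M$, let $\lambda(\ell)$ be the value of $\ell$ on $Y$. The map $\lambda\colon M\to\F_p$ is linear, and it vanishes on $JM$ because $Y$ is $G$-invariant. A point $y\in S^W$ belongs to $Y$ iff $\ell(y)=\lambda(\ell)$ for all $\ell\in M$. Indeed, $Y$ is closed and its projections to finite sets of sites are affine subspaces.

Let $J_q$ be the ideal generated by the elements $g_i^q-1=(g_i-1)^q$. Then $J_q\subseteq J^k$, and so $\lambda$ vanishes on $M\cap J_qL$. Hence $\lambda$ extends to a linear map $L\to\F_p$ that vanishes on $J_qL$. Every linear map $L\to\F_p$ is the evaluation at some point $y\in S^W$. In our case, $y\in Y$ since the map extends $\lambda$, and $y$ is fixed by $qG$ since the map vanishes on $J_qL$. The sets $C_\omega=h^{-1}(y(\omega))$ form a $q$-narrowing.
\end{proof}

Putting the rounds together, we obtain our main technical result.

\begin{theorem}\label{t:periodic}
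Every nonempty, closed and translation-invariant set $X\subseteq A^{V\times\Z^d}$ that is preserved by an idempotent WNU operation contains a periodic point.
\end{theorem}
\begin{proof}
List the subuniverses with at least two elements as $B_1,\dots,B_s$, in the order of non-increasing size; note that $s<c$. We construct consistent periodic bounds $\rho_0,\dots,\rho_s$ such that $\rho_j$ takes none of the values $B_1,\dots,B_j$.

Let $\rho_0$ have the constant value $A$. Given $\rho_{j-1}$ of period $N$, we apply the construction above to $\rho=\rho_{j-1}$ and $B=B_j$. By Fact~\ref{f:cases} and Lemmas~\ref{l:helly} and~\ref{l:lin}, there is a $q$-narrowing $(C_\omega)$. We set $\rho_j(\omega)=C_\omega$ for $\omega\in W$, and $\rho_j(\omega)=Z_\omega$ otherwise. This bound is consistent, has period $qN$ and does not take the value $B_j$. Nor does it take a value $B_i$ with $i<j$, because $\rho_j(\omega)\subseteq\rho_{j-1}(\omega)$, and $\rho_{j-1}(\omega)$ differs from $B_i$ and has at most $|B_i|$ elements.

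All values of $\rho_s$ are singletons. The unique point of $X_{\rho_s}$ is therefore periodic.
\end{proof}

\begin{theorem}\label{t:main}
For any language $\Gamma$ and any $d\ge2$, the following are equivalent:
\begin{description}
\item[\rm $(i)$] $\Gamma$ has a WNU polymorphism;
\item[\rm $(ii)$] every satisfiable $d$-dimensional specification over $\Gamma$ has a periodic model;
\item[\rm $(iii)$] $\Per_d(\Gamma)$ is decidable.
\end{description}
If these conditions fail, then $\Per_d(\Gamma)$ is $\Pi^0_1$-complete.
\end{theorem}
\begin{proof}
Theorem~\ref{t:periodic} shows that $(i)$ implies $(ii)$. By compactness, a specification has no model iff some finite set of translates of its rules is unsatisfiable. So $\Per_d(\Gamma)$ is always in $\Pi^0_1$. To derive $(iii)$ from $(ii)$, we use the argument of Wang (1961): search in parallel for such a finite set and for a model of period $N=1,2,\dots$. One of the two searches succeeds. The remaining claims follow from Proposition~\ref{p:hard}.
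\end{proof}

The decision procedure is the same for all $d$, and so the dimension can be part of the input.

\section{One-Dimensional Specifications}\label{sec:one}

We now show that, for $d=1$, each round multiplies the period by at most a polynomial factor. Let $X$ be the set of models of a satisfiable specification $\Pi$, and let $w\ge1$ be the least positive integer that bounds all the differences $|u_i-u_j|$ in its rules. We keep the notation $\rho$, $N$, $G$, $Z$ of Section~\ref{sec:models} and set $n=|V|\cdot w\cdot|A|$.

The \emph{window graph} has the vertices $(j,a)$, where $j\in\Z/N\Z$ and $a\in A^{V\times\{0,\dots,w-1\}}$. Consider any block of $w+1$ columns that, when placed at the times $j,\dots,j+w$, respects $\rho$ and all the translates of rules lying within it. For each such block, there is an edge from $(j,a)$ to $(j+1,a')$, where $a$ and $a'$ are its first and last $w$ columns. The points of $X_\rho$ correspond to the bi-infinite walks whose vertex at time $t$ has the first component $t\bmod N$.

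Call a continuous function from $Z$ to a finite set \emph{recurrent} if it is invariant under some nonzero translation in $G$. The next lemma limits the amount of information that such functions can carry.

\begin{lemma}\label{l:splice}
Any family of recurrent functions takes at most $2^n$ joint values on $Z$.
\end{lemma}
\begin{proof}
We claim that $Z$ consists of the walks all of whose edges lie on cycles. An edge that lies on no cycle occurs at most once in a walk. The sets of walks using it at times $t+g$, for $g\in G$, are then pairwise disjoint and of equal measure. So they have measure 0 and, being clopen, do not meet $Z$. Conversely, if all edges of a walk lie on cycles, then each of its finite segments extends to a periodic walk. The finite $G$-orbit of a periodic walk supports an invariant measure, and so lies in $Z$. As $Z$ is closed, the claim follows.

Suppose $z,z'\in Z$ agree at the times $0,\dots,w-1$. Let $z''$ coincide with $z$ at all times $t<w$ and with $z'$ at all times $t\ge0$. By the claim, $z''\in Z$. A recurrent function $\varphi$ depends on finitely many sites. By invariance, these sites can be moved arbitrarily far into the past, which gives $\varphi(z'')=\varphi(z)$. They can also be moved into the future, which gives $\varphi(z'')=\varphi(z')$. Thus, the values of all recurrent functions are determined by one of $|A|^{|V|w}\le2^n$ windows.
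\end{proof}

\begin{lemma}\label{l:bound}
For $d=1$, there is a $q$-narrowing with $q\le(c\cdot c!\cdot n)^c$.
\end{lemma}
\begin{proof}
Consider first the cases (abs) and (free). Let $K$ be a component with $|K|\ge2$. If $H_K$ is trivial, then $K$ satisfies~\eqref{eq:q} for every $q$. Otherwise, $H_K=mG$ for some $m\ge1$, and $K$ has $m$ distinct translates $K_1,\dots,K_m$. Each $K_i$ contains two disjoint events $E_i^0$ and $E_i^1$. Events in different components intersect. So, by Lemma~\ref{l:events}~$(ii)$, the events $E_1^{b_1},\dots,E_m^{b_m}$ have a common point for every $(b_1,\dots,b_m)\in\{0,1\}^m$. The indicator functions of $E_1^0,\dots,E_m^0$ therefore take $2^m$ joint values. They are invariant under $c!\,mG$, and so Lemma~\ref{l:splice} gives $m\le n$.

Let $q$ be the product, over all primes $p'\le c$, of the least power of $p'$ that is at least $c!\,n$. For every $m\le n$, the number $c!\,m$ divides $\mathrm{lcm}(q,m)$: its prime-power factors with $p'\le c$ divide $q$, and the others divide $m$. Hence $q$ satisfies~\eqref{eq:q}, and $q\le(c\cdot c!\cdot n)^c$.

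In the case (lin), write $g=g_1$. Let $T$ be the submodule of $L/M$ consisting of the elements annihilated by a power of $g-1$. It is finitely generated, and so has a finite dimension $r$ over $\F_p$. Then $(g-1)^r$ annihilates $T$. If $\ell=(g-1)^{r+1}\ell'$ belongs to $M$, then $\ell'+M\in T$, whence $(g-1)^r\ell'\in M$ and $\ell\in JM$. So we can take $k=r+1$ in Lemma~\ref{l:lin}. Let $q$ be the least power of $p$ with $q\ge r+1$.

To bound $r$, take $\ell_1,\dots,\ell_r\in L$ representing a basis of $T$. No nontrivial linear combination of them is constant on the affine space $Y$, and so they take all $p^r$ joint values on $Y$. The functional $(g^q-1)\ell_i=(g-1)^q\ell_i$ lies in $JM$ and hence vanishes on $Y$. Thus the $\ell_i$, composed with the map $Z\to Y$, are recurrent. Lemma~\ref{l:splice} gives $r\le n$, and so $q\le p(n+1)\le(c\cdot c!\cdot n)^c$.
\end{proof}

\begin{theorem}\label{t:one}
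If $\Gamma$ has a WNU polymorphism, then every satisfiable one-dimensional specification over $\Gamma$ has a model of polynomial period, and $\Per_1(\Gamma)$ is in \textup{P}. Otherwise, $\Per_1(\Gamma)$ is \textsc{PSpace}-complete.
\end{theorem}
\begin{proof}
The proof of Theorem~\ref{t:periodic} uses fewer than $c$ rounds, and the estimate in Lemma~\ref{l:bound} does not depend on $N$. We thus obtain a model of period at most $(c\cdot c!\cdot n)^{c^2}$, which is polynomial in the size of $\Pi$ for a fixed $\Gamma$. The models of period $N$ are the solutions of a finite instance of $\CSP(\Gamma)$ with the variables $V\times\Z/N\Z$. By Fact~\ref{f:csp}~$(i)$, we can test all $N$ up to this bound in polynomial time.

For an arbitrary $\Gamma$, a model exists iff the window graph for $N=1$ and $\rho\equiv A$ has a cycle. This can be checked in nondeterministic polynomial space, and so in \textsc{PSpace}. Hardness was shown in Proposition~\ref{p:hard}.
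\end{proof}

Example~\ref{ex:basic} shows that the period can grow linearly with $w$, and also with $|V|$.

\section{Metric Rules over Dense Time}\label{sec:dense}

Finally, we let the variables take a value at every real moment of time. A \emph{metric rule} over $\Gamma$ has the form
$$\forall t_1,\dots,t_k\ \Bigl(\bigwedge_{i<j}t_i-t_j\in\iota_{ij}\ \to\ R\bigl(x_1(t_1),\dots,x_k(t_k)\bigr)\Bigr),$$
where $R\in\Gamma$ and the $\iota_{ij}$ are bounded intervals with rational endpoints. They can be open, closed, half-open or punctual. We call the premise the \emph{guard} of the rule. A model is a map $\sigma\colon V\times\R\to A$ satisfying all the rules, and no regularity is required of it. Let $\delta$ be the greatest common divisor of the endpoints, with $\delta=1$ if all of them are 0. We assume that the endpoints are given in unary as multiples of $\delta$.

Brandt et al.\ (2018) derive their decomposition into sections from the canonical model. For our rules, it follows from compactness; a Ramsey argument to a similar effect was used by Voigt (2017).

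\begin{lemma}\label{l:sections}
A satisfiable finite set of metric rules has a model that is constant on each section $[j\delta,(j+1)\delta)$, for $j\in\Z$.
\end{lemma}
\begin{proof}
By rescaling, we may assume that $\delta=1$. Let $\sigma$ be a model. For $\theta\in(0,1)$, define $\sigma_\theta\in A^{V\times\Z}$ by $\sigma_\theta(x,j)=\sigma(x,j+\theta)$. Let $\sigma^*$ be an accumulation point of the sequence $\sigma_{1/2},\sigma_{1/3},\dots$. We show that $(x,t)\mapsto\sigma^*(x,\lfloor t\rfloor)$ is a model.

Suppose $t_1,\dots,t_k$ satisfy the guard of a rule. For infinitely many $\theta$, the map $\sigma_\theta$ agrees with $\sigma^*$ at the sites $(x_i,\lfloor t_i\rfloor)$, $1\le i\le k$. Among them, choose $\theta_1,\dots,\theta_k$ that are ordered in the same way as the fractional parts of $t_1,\dots,t_k$, including ties. The guard depends only on the integer parts and on this order, and so it holds for $t_i'=\lfloor t_i\rfloor+\theta_i$. Therefore, the tuple of the values $\sigma^*(x_i,\lfloor t_i\rfloor)=\sigma(x_i,t_i')$ is in $R$.
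\end{proof}

\begin{theorem}\label{t:dense}
$(i)$ Satisfiability of finite sets of metric rules over $\Gamma$ is in \textup{P} if $\Gamma$ has a WNU polymorphism, and \textsc{PSpace}-complete otherwise.

$(ii)$ For rules whose intervals are punctual with endpoints in $\Z+\Z\sqrt2$, satisfiability is decidable iff $\Gamma$ has a WNU polymorphism.
\end{theorem}
\begin{proof}
$(i)$ Let $\delta=1$. We replace each metric rule by all the rules $R(x_1@u_1,\dots,x_k@u_k)$ such that $u_1=0$ and some tuple satisfying the guard has the integer parts $u_1,\dots,u_k$. Since $k$ is bounded for a fixed $\Gamma$, this takes polynomial time. The models of the resulting specification correspond to those models of the metric rules that are constant on sections. By Lemma~\ref{l:sections}, we obtain a reduction to $\Per_1(\Gamma)$. Conversely, a one-dimensional specification can be read as a set of metric rules with punctual intervals, and this does not affect its satisfiability. It remains to apply Theorem~\ref{t:one}.

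$(ii)$ Such rules only relate moments in the same coset of $\Z+\Z\sqrt2\cong\Z^2$. After discarding the rules with contradictory guards, we have the same two-dimensional specification on every coset, and every such specification arises in this way. The claim follows from Theorem~\ref{t:main}.
\end{proof}

\section{Conclusions and Future Work}

We have shown that a finite constraint language has a decidable periodic problem in dimension $d\ge 2$ exactly when it has a WNU polymorphism. Unless P${}={}$NP, these are exactly the languages whose finite instances are tractable, and so the pattern observed by Freedman holds for all finite-domain CSPs. In dimension one, and for metric rules over the real line, the same condition separates polynomial time from \textsc{PSpace}-completeness. Horn rules are the special case in which the narrowing requires no choices.

Our proof gives no explicit complexity bound for $d\ge2$. Lemma~\ref{l:splice} relies on the fact that a window of bounded size separates the past from the future, which has no analogue on the plane. We do not know whether a polynomial period suffices in every fixed dimension. If it does, then `decidable' in Theorem~\ref{t:main} can be replaced by `in P'.

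Our specifications also contain no facts about particular moments. Such facts change the picture: Brandt et al.\ (2018) use them, together with punctual Horn rules, to simulate Turing machines. It would be interesting to classify the languages that remain tractable in the presence of data.

\section*{References}
\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{1pt}\setlength{\parsep}{0pt}}
\item Alur, R., \& Henzinger, T.\,A. (1993). Real-time logics: Complexity and expressiveness. \emph{Information and Computation}, 104(1).
\item Barto, L., Brady, Z., Bulatov, A., Kozik, M., \& Zhuk, D. (2024). Unifying the three algebraic approaches to the CSP via minimal Taylor algebras. \emph{TheoretiCS}, 3.
\item Barto, L., \& Kozik, M. (2016). Robustly solvable constraint satisfaction problems. \emph{SIAM Journal on Computing}, 45(4).
\item Barto, L., Opr\v sal, J., \& Pinsker, M. (2018). The wonderland of reflections. \emph{Israel Journal of Mathematics}, 223(1).
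\item Berger, R. (1966). The undecidability of the domino problem. \emph{Memoirs of the AMS}, 66.
\item Brandt, S., Kalayc{\i}, E.\,G., Ryzhikov, V., Xiao, G., \& Zakharyaschev, M. (2018). Querying log data with metric temporal logic. \emph{Journal of Artificial Intelligence Research}, 62.
\item Bulatov, A. (2017). A dichotomy theorem for nonuniform CSPs. In \emph{Proc.\ FOCS}.
\item Bulatov, A., Jeavons, P., \& Krokhin, A. (2005). Classifying the complexity of constraints using finite algebras. \emph{SIAM Journal on Computing}, 34(3).
\item Chen, H. (2005). Periodic constraint satisfaction problems: Tractable subclasses. \emph{Constraints}, 10(2).
\item Eisenbud, D. (1995). \emph{Commutative Algebra with a View Toward Algebraic Geometry}. Springer.
\item Freedman, M.\,H. (1998). $K$-SAT on groups and undecidability. In \emph{Proc.\ STOC}.
\item Kitchens, B., \& Schmidt, K. (1989). Automorphisms of compact groups. \emph{Ergodic Theory and Dynamical Systems}, 9(4).
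\item Klin, B., Kopczy\'nski, E., Ochremiak, J., \& Toru\'nczyk, S. (2015). Locally finite constraint satisfaction problems. In \emph{Proc.\ LICS}.
\item Marathe, M.\,V., Hunt, H.\,B., Rosenkrantz, D.\,J., \& Stearns, R.\,E. (1998). Theory of periodically specified problems: Complexity and approximability. In \emph{Proc.\ IEEE Conference on Computational Complexity}.
\item Mar\'oti, M., \& McKenzie, R. (2008). Existence theorems for weakly symmetric operations. \emph{Algebra Universalis}, 59.
\item Orlin, J.\,B. (1981). The complexity of dynamic languages and dynamic optimization problems. In \emph{Proc.\ STOC}.
\item Salo, V., \& T\"orm\"a, I. (2012). On shift spaces with algebraic structure. In \emph{Proc.\ CiE}.
\item Voigt, M. (2017). The Bernays--Sch\"onfinkel--Ramsey fragment with bounded difference constraints over the reals is decidable. In \emph{Proc.\ FroCoS}.
\item Wang, H. (1961). Proving theorems by pattern recognition II. \emph{Bell System Technical Journal}, 40(1).
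\item Zhuk, D. (2020). A proof of the CSP dichotomy conjecture. \emph{Journal of the ACM}, 67(5).
\item Zhuk, D. (2021). Strong subalgebras and the constraint satisfaction problem. \emph{Journal of Multiple-Valued Logic and Soft Computing}, 36.
\end{list}

\end{document}
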